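# A complex surface has at most two Kodaira fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a compact complex surface admits at most two holomorphic submersions with connected fibres onto curves of genus at least two. In particular there are no triple Kodaira fibrations. This answers a question of Catanese and of Salter. It follows that a 4-manifold homotopy equivalent to a complex surface is a surface bundle over a surface, with base and fibre of genus at least two, in at most two ways. In contrast, we construct surface bundles with nonzero signature and arbitrarily many fiberings, which answers the other half of Salter's question.

## 1. Introduction

All manifolds are connected unless stated otherwise. A *smooth fibration* of a compact complex manifold $X$ will mean a holomorphic submersion $p\colon X\to B$ with connected fibres onto a compact Riemann surface of genus at least $2$. Two smooth fibrations are *distinct* if they do not have the same fibres. A *Kodaira fibration* is a smooth fibration of a complex surface that is not a holomorphic fibre bundle.

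A *fibering* of a closed smooth 4-manifold $E$ is a smooth bundle $F\to E\to B$ whose base and fibre are closed orientable surfaces of genus at least $2$. As in [S1, S2, LP], two fiberings are *distinct* if their fibre subgroups $\pi_1F\subset\pi_1E$ differ.

The surfaces of Atiyah [A] and Kodaira [K] carry two distinct Kodaira fibrations. This led to the following questions.

> **Catanese [Ca, Question 10].** How many Kodaira fibrations can a given algebraic surface possess? Do there exist surfaces with three distinct Kodaira fibrations?

> **Salter [S2, Question 3.3].** Can a complex surface admit three or more fiberings? More generally, can a 4-manifold with nonzero signature admit three or more fiberings?

Salter also asks there whether manifolds of Atiyah–Kodaira type have only their two known fiberings, and whether some finite cover of one has a third.

### Previous results

Johnson [J] proved that a 4-manifold has only finitely many fiberings. Salter [S2] bounded their number by $\sigma_0(d)(d+1)^{2d+6}$, where $\chi(E)=4d$ and $\sigma_0$ counts divisors. He also built manifolds with arbitrarily many fiberings, but these have signature zero and are not complex.

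Salter [S1] proved that the fibering is unique for nontrivial bundles with monodromy in the Johnson kernel. Chen [Ch] proved that a classical Atiyah–Kodaira manifold has exactly two fiberings, and further Atiyah–Kodaira manifolds are treated in [ST].

For a general surface with three Kodaira fibrations $X\to B_i$, the strongest restriction I know is due to Llosa Isenrich and Py [LP, Theorem 2]: the image of $\pi_1X$ in $\pi_1B_1\times\pi_1B_2\times\pi_1B_3$ has finite index. To my knowledge, no bound independent of the surface was known.

### New results

**Theorem A.** *A compact complex surface admits at most two distinct smooth fibrations. In particular, it admits at most two distinct Kodaira fibrations.*

The Atiyah–Kodaira surfaces show that this bound is sharp.

**Corollary B.** *A closed smooth 4-manifold homotopy equivalent to a compact complex surface has at most two distinct fiberings. If a complex surface has two distinct Kodaira fibrations, then it and all of its finite unramified covers have exactly two fiberings.*

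The main step is a description of all surfaces with two smooth fibrations.

**Theorem C.** *Let $p_i\colon X\to B_i$ ($i=1,2$) be distinct smooth fibrations of a compact complex surface. Let $R=\sum_C(m_C-1)C$ be the ramification divisor of $(p_1,p_2)\colon X\to B_1\times B_2$, written as a sum over its irreducible components.*

1. *Near each point of $C$, the map $(p_1,p_2)$ has the form $(t,y)\mapsto(t,t+y^{m_C})$ in suitable local coordinates on $X$, $B_1$ and $B_2$.*
2. *The curves $C$ are smooth and pairwise disjoint, and each $p_i|_C\colon C\to B_i$ is an unramified covering.*
3. *The self-intersection numbers and the signature are given by*
$$C^2=-\frac{2g(C)-2}{m_C},\qquad 3\sigma(X)=\sum_C\Big(m_C-\frac1{m_C}\Big)\big(2g(C)-2\big).$$
4. *If $p_1$ is a Kodaira fibration, then $R\neq0$. Hence $B_1$ and $B_2$ have a common finite unramified holomorphic cover.*

Catanese and Rollenske [CR] study *double étale* Kodaira fibrations, for which the branch curve in $B_1\times B_2$ is assumed to be smooth and unramified over both factors. Theorem C shows that the corresponding property of the ramification curve in $X$ is automatic.

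Nonzero signature cannot replace the complex structure in Corollary B.

**Theorem D.** *There is an integer $s>0$ such that, for every $k\ge1$, some closed oriented 4-manifold of signature $s$ has at least $2^{2k+1}$ distinct fiberings.*

Finally, Theorem A extends to all dimensions in the following form.

**Theorem E.** *If $p_i\colon M\to B_i$ ($i=1,2,3$) are pairwise distinct smooth fibrations of a compact complex manifold, then $(p_1,p_2,p_3)\colon M\to B_1\times B_2\times B_3$ is surjective.*

### The method

The last step in the proof of Theorem A is a cup-product obstruction of the kind used by Salter [S1]. To rule out an additional fibering, he determines the homology class of its fibre in terms of a known fibering. He then uses the fact that the intersection number of two fibres is the degree of the *bi-projection* to the product of the bases.

Salter determines the fibre class using the Johnson homomorphism, which requires Torelli monodromy. For complex surfaces we use instead the ramification divisor $R_{1j}$ of the bi-projection $(p_1,p_j)$. If $F_j$ is a fibre of $p_j$, then
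$$(2g(B_j)-2)[F_j]=K_X-p_1^*K_{B_1}-R_{1j}$$
in cohomology. We show that three smooth fibrations would satisfy $R_{12}=R_{13}$. Then $[F_2]$ and $[F_3]$ are proportional, so the bi-projection $(p_2,p_3)$ has degree zero, which is impossible.

## 2. Two fibrations

We give every compact Riemann surface of genus at least $2$ its conformal metric of curvature $-1$. A *Poincaré coordinate* at a point is a holomorphic coordinate $z$, centred there, in which this metric is $4|dz|^2/(1-|z|^2)^2$. As a germ, it is unique up to multiplication by a constant of modulus $1$.

**Lemma 2.1.** *Let $p_1,p_2$ be distinct smooth fibrations of a compact complex manifold. Then $p_2$ is nonconstant on every fibre of $p_1$.*

*Proof.* Suppose $p_2$ is constant on one fibre of $p_1$. By Ehresmann's theorem, its restriction to every fibre of $p_1$ is null-homotopic. Each restriction therefore lifts to a holomorphic map to the unit disc, and so is constant. Thus every fibre of $p_1$ lies in a fibre of $p_2$. Both are compact connected smooth hypersurfaces, so they are equal. This contradicts distinctness. ∎

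For the rest of this section, $X$ is a compact complex surface with distinct smooth fibrations $p_i\colon X\to B_i$ ($i=1,2$), with fibres $F_i$. Put $L_i=p_i^*K_{B_i}$, whose cohomology class is $(2g(B_i)-2)[F_i]$. Lemma 2.1 gives $F_1\cdot F_2=\deg(p_2|_{F_1})>0$. Hence
$$L_i^2=0,\qquad L_1\cdot L_2>0. \tag{1}$$

Let $R_{12}$ be the zero divisor of the section $dp_1\wedge dp_2$ of $K_X\otimes L_1^{-1}\otimes L_2^{-1}$, and let $|R_{12}|$ be its support. On a fibre $F$ of $p_1$, this section vanishes exactly at the finitely many critical points of $p_2|_F$. The same holds with the indices exchanged. So $R_{12}$ is an effective divisor, possibly zero, and both $p_1$ and $p_2$ are nonconstant on each of its components. In additive notation,
$$K_X=L_1+L_2+R_{12}. \tag{2}$$

The next lemma is a case of the classical uniqueness of hyperbolic metrics with prescribed cone angles (see [He]). We include the proof.

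**Lemma 2.2.** *Let $f_i\colon S\to B_i$ ($i=1,2$) be nonconstant holomorphic maps from a compact Riemann surface. If $f_1$ and $f_2$ have the same ramification divisor, then the pullbacks of the two hyperbolic metrics are equal.*

*Proof.* Away from the ramification points, write the pullbacks in a local coordinate $s$ as $e^{\varphi_i}|ds|^2$. Curvature $-1$ means $\Delta\varphi_i=2e^{\varphi_i}$. Since the ramification divisors agree, $f_1'/f_2'$ is holomorphic and nowhere zero in local coordinates. Therefore $v=\varphi_1-\varphi_2$ extends to a smooth function on all of $S$.

We have $\Delta v=2(e^v-1)e^{\varphi_2}$, and by continuity this also holds at the ramification points. Multiplying by $v$ and integrating gives
$$-\int_S|\nabla v|^2=2\int_S v(e^v-1)\,f_2^*dA,$$
where $dA$ is the hyperbolic area form of $B_2$. The left side is nonpositive, while $v(e^v-1)>0$ wherever $v\ne0$. Hence $v=0$. ∎

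**Proposition 2.3.** *Let $x\in|R_{12}|$, and let $z_1$ be a Poincaré coordinate at $p_1(x)$. There is a unique Poincaré coordinate $z_2$ at $p_2(x)$ such that the functions $u_i=z_i\circ p_i$ satisfy $du_1=du_2$ at $x$. For this choice,*
$$u_2-u_1=y^m$$
*near $x$, where $m\geq2$ and $(u_1,y)$ is a holomorphic coordinate system centred at $x$.*

*Proof.* Start with any Poincaré coordinate $z_2$ at $p_2(x)$. Put $t=u_1$, complete it to coordinates $(t,w)$ centred at $x$, and write $u_2=\phi(t,w)$. Then $R_{12}$ is defined by $\phi_w=0$. Since $p_2$ is a submersion, $\phi_t(x)\ne0$.

*Step 1: the two projections of a component have the same ramification.* Let $\nu\colon S\to C$ be the normalization of a component of $R_{12}$ through $x$, and let $s_0\in\nu^{-1}(x)$. Near $s_0$, set $a=u_1\circ\nu$ and $b=u_2\circ\nu$. Both are nonconstant. Since $\phi_w\circ\nu=0$, the chain rule gives
$$b'=(\phi_t\circ\nu)\,a'. \tag{3}$$
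So $a'$ and $b'$ vanish to the same order at $s_0$. The same computation applies at every point of $S$. Thus $p_1\circ\nu$ and $p_2\circ\nu$ have the same ramification divisor.

*Step 2: after rotating $z_2$, we have $u_2=u_1$ on $|R_{12}|$ near $x$.* By Lemma 2.2,
$$\frac{|a'|}{1-|a|^2}=\frac{|b'|}{1-|b|^2}.$$
Near a point where $a'\neq0$, the map $b\circ a^{-1}$ is therefore a holomorphic local isometry of the unit disc. It is the restriction of an automorphism $T$ of the disc. By the identity theorem, $b=T\circ a$ near $s_0$.

Since $a(s_0)=b(s_0)=0$, we have $T(z)=\lambda z$ with $|\lambda|=1$. By (3), $\lambda=\phi_t(x)$. In particular, $\lambda$ is the same for all branches of $|R_{12}|$ at $x$.

Replace $z_2$ by $\lambda^{-1}z_2$. This is the unique choice for which $du_1=du_2$ at $x$. The function $f=u_2-u_1$ now vanishes on every branch of $|R_{12}|$ at $x$. Since $R_{12}$ is defined by $f_w=0$, we have, near $x$,
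$$f_w=0\ \Longrightarrow\ f=0. \tag{4}$$

*Step 3: the normal form.* By Lemma 2.1, $f(0,w)$ is not identically zero. Let $m\geq2$ be its order at $w=0$. Choose a small $\varepsilon>0$. By Rouché's theorem, for all sufficiently small $t$, the functions $f(t,\cdot)$ and $f_w(t,\cdot)$ have respectively $m$ and $m-1$ zeros in $|w|<\varepsilon$, counted with multiplicity.

Suppose $f(t,\cdot)$ has $r$ distinct zeros there. They account for exactly $m-r$ zeros of $f_w(t,\cdot)$, and by (4) there are no others. Hence $r=1$.

The Weierstrass polynomial of $f$ thus has a single root $c(t)$ for each small $t$. This root is holomorphic in $t$, since $-mc(t)$ is a coefficient of the polynomial. So $f=e\cdot(w-c(t))^m$ with $e$ a unit. Take $y=e^{1/m}(w-c(t))$. ∎

We call the coordinate systems $(t,y)=(u_1,y)$ of Proposition 2.3 *normal charts*.

**Proof of Theorem C.** In a normal chart, $du_1\wedge du_2=my^{m-1}dt\wedge dy$. Thus $|R_{12}|$ is locally the smooth curve $y=0$, with multiplicity $m-1$. Both $u_1$ and $u_2$ restrict to the coordinate $t$ on this curve. This proves parts 1 and 2.

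Put $\kappa_C=2g(C)-2$. By part 2, $L_1\cdot C=L_2\cdot C=\kappa_C>0$. Adjunction, equation (2) and the disjointness of the components give
$$\kappa_C=K_X\cdot C+C^2=2\kappa_C+m_CC^2.$$
Hence $C^2=-\kappa_C/m_C$ and $K_X\cdot C=(1+1/m_C)\kappa_C$. Adjunction on the fibres gives
$$K_X\cdot L_i=(2g(F_i)-2)(2g(B_i)-2)=\chi(X),$$
the topological Euler characteristic. Intersecting (2) with $K_X$ now yields
$$K_X^2=2\chi(X)+\sum_C\Big(m_C-\frac1{m_C}\Big)\kappa_C.$$
Part 3 follows from Hirzebruch's formula $3\sigma(X)=K_X^2-2\chi(X)$.

If $R_{12}=0$, then $(p_1,p_2)$ is an unramified covering. For a disc $D\subset B_1$, the space $p_1^{-1}(D)$ then covers $D\times B_2$, so it is holomorphically a product over $D$. Thus $p_1$ is a holomorphic fibre bundle. This proves part 4, since any component $C$ is a common unramified cover of $B_1$ and $B_2$. ∎

## 3. Three fibrations

Suppose now that $p_1,p_2,p_3$ are pairwise distinct smooth fibrations of a compact complex surface $X$. Section 2 applies to each pair. We show that $|R_{12}|$ and $|R_{13}|$ coincide near any point where they meet, and then that every component of one meets the other.

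### 3.1. The ramification curves cannot cross

**Lemma 3.1.** *Let $\alpha,\beta,\gamma\in\mathbb C\{t,w\}$ vanish at the origin, and suppose that $\alpha_w,\beta_w,\gamma_w$ are units. If*
$$\alpha^l+\beta^m+\gamma^n=0\qquad\text{with } l,m,n\ge2,$$
*then $\alpha,\beta,\gamma$ define the same germ of curve.*

*Proof.* The three curves are smooth. If two of them coincide, the equation shows that all three do. Suppose, then, that they are pairwise distinct.

Let $b$ and $c$ be the orders of vanishing of $\beta$ and $\gamma$ restricted to the curve $\alpha=0$. These are finite and positive. Restricting the equation to this curve gives $mb=nc$. Differentiating the equation in $w$ and then restricting gives, since $l\geq2$,
$$m\beta^{m-1}\beta_w=-n\gamma^{n-1}\gamma_w\qquad\text{on }\{\alpha=0\}.$$
So $(m-1)b=(n-1)c$. Hence $b=c$ and $m=n$. By symmetry $l=m=n$, and therefore
$$-\gamma^m=\prod_{\zeta^m=-1}(\alpha-\zeta\beta).$$

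The ring $\mathbb C\{t,w\}$ is factorial and $\gamma$ is prime. Each factor on the right is a nonunit, so each is divisible by $\gamma$. There are at least two factors, and subtracting two of them shows that $\gamma$ divides $\beta$. This is a contradiction. ∎

**Proposition 3.2.** *If $x\in|R_{12}|\cap|R_{13}|$, then $|R_{12}|$ and $|R_{13}|$ coincide near $x$.*

*Proof.* Fix a Poincaré coordinate $z_1$ at $p_1(x)$. By Proposition 2.3, there are Poincaré coordinates $z_2,z_3$ such that the functions $u_i=z_i\circ p_i$ satisfy $du_1=du_2=du_3$ at $x$. In particular $x\in|R_{23}|$. By its uniqueness statement, Proposition 2.3 applies to all three pairs with these same coordinates. Thus
$$u_2-u_1=\alpha^l,\qquad u_3-u_2=\beta^m,\qquad u_1-u_3=\gamma^n,$$
where $l,m,n\ge2$ and each of $d\alpha,d\beta,d\gamma$ is linearly independent of $du_1$ at $x$.

The three left sides sum to zero. Lemma 3.1, applied in coordinates $(t,w)$ with $t=u_1$, gives $\{\alpha=0\}=\{\gamma=0\}$. These are the germs of $|R_{12}|$ and $|R_{13}|$. ∎

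### 3.2. The ramification curves must meet

The next proof is a concrete form of the classical fact, due to Weil, that a line bundle on a compact curve with a holomorphic connection has degree zero.

**Proposition 3.3.** *Every component $C$ of $R_{12}$ meets $|R_{13}|$.*

*Proof.* Suppose that $C\cap|R_{13}|=\emptyset$. Put $m=m_C\ge2$ and $h=p_3|_C\colon C\to B_3$. Since $C^2<0$, the curve $C$ is not a fibre of $p_3$. So $h$ is nonconstant.

Fix a nonzero holomorphic 1-form $\theta$ on $B_3$. In a normal chart $(t,y)$ for $(p_1,p_2)$ at a point of $C$, write
$$p_3^*\theta\equiv\big(a_0(t)+a_1(t)y+O(y^2)\big)\,dy\pmod{dt}.$$
To compute these coefficients, choose a local coordinate $z$ on $B_3$ and write
$$\theta=k(z)\,dz,\qquad z\circ p_3=b_0(t)+b_1(t)y+b_2(t)y^2+O(y^3).$$
Here $b_0=z\circ h$ is nonconstant. The function $b_1$ has no zeros, precisely because $C$ misses $|R_{13}|$. We obtain
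$$a_0=k(b_0)\,b_1,\qquad a_1=k'(b_0)\,b_1^2+2k(b_0)\,b_2. \tag{5}$$
In particular $a_0$ is not identically zero.

*Claim: the local functions $a_1/a_0^2$ define a global meromorphic function $G$ on $C$.*

Let $(\tilde t,\tilde y)$ be another normal chart, with coefficients $\tilde a_0,\tilde a_1$. Let $x\in C$ lie in both charts, and let $F$ be the fibre of $p_1$ through $x$. On $F$, both $y^m$ and $\tilde y^m$ are pullbacks under $p_2$ of local coordinates on $B_2$ centred at $p_2(x)$. Hence, on $F$,
$$\tilde y^m=c\,y^m\big(1+O(y^m)\big),\qquad c\ne0.$$
Taking roots gives $\tilde y=\mu y+O(y^{m+1})$ with $\mu\ne0$. Since $m\ge2$, there is no quadratic term, so $d\tilde y=(\mu+O(y^2))\,dy$ on $F$. Comparing the two expansions of $p_3^*\theta|_F$ gives
$$a_0=\mu\,\tilde a_0,\qquad a_1=\mu^2\,\tilde a_1\qquad\text{at }x.$$
This proves the claim.

Consider the meromorphic 1-form $\eta=G\cdot h^*\theta$ on $C$. By (5), it is given locally by
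$$\eta=\frac{a_1}{a_0^2}\,k(b_0)\,db_0=\frac{d\big(k(b_0)\big)}{k(b_0)}+\frac{2b_2}{b_1^2}\,db_0.$$
The last term is holomorphic. So the residue of $\eta$ at any point is the multiplicity of that point in the divisor $h^*(\operatorname{div}\theta)$. Therefore
$$\sum_{x\in C}\operatorname{Res}_x\eta=\deg(h)\,\big(2g(B_3)-2\big)>0.$$
This contradicts the residue theorem. ∎

### 3.3. Proof of Theorem A

By Propositions 3.3 and 3.2, every component of $R_{12}$ is a component of $R_{13}$. Exchanging $p_2$ and $p_3$ gives the converse.

By part 3 of Theorem C, the multiplicity of a component $C$ in either divisor is
$$-\frac{2g(C)-2}{C^2}-1.$$
This depends only on the curve $C\subset X$. Hence $R_{12}=R_{13}$ as divisors, including the case where both are zero.

Equation (2), for the pairs $(p_1,p_2)$ and $(p_1,p_3)$, now gives $L_2=L_3$. So $L_2\cdot L_3=L_2^2=0$. This contradicts (1) for the pair $(p_2,p_3)$. ∎

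**Remark.** The hypotheses on the genus, on compactness and on critical points are all needed. The square of an elliptic curve has infinitely many submersions onto elliptic curves. The noncompact surface $\mathcal M_{0,5}$ has five forgetful submersions onto the hyperbolic curve $\mathcal M_{0,4}$. A smooth surface cut out by general very ample divisors in a product of $n$ curves of genus at least $2$ has $n$ fibrations, if singular fibres are allowed.

### 3.4. Proof of Corollary B

We use the following theorem of Hillman and Kotschick ([Ko]; see also [Hi, Chapter 13]).

> *Let $X$ be a compact complex surface and $N$ a normal subgroup of $\pi_1X$. Suppose that $N$ and $\pi_1X/N$ are the fundamental groups of closed orientable surfaces of genera $g,b\geq2$, and that $\chi(X)=4(g-1)(b-1)$. Then $N=\ker p_*$ for a smooth fibration $p$ of $X$.*

Let $E$ be homotopy equivalent to a compact complex surface $X$. Every fibre subgroup of $\pi_1E\cong\pi_1X$ satisfies these hypotheses, since $\chi(X)=\chi(E)$. Smooth fibrations with the same fibres have the same kernel. So three distinct fiberings of $E$ would give three distinct smooth fibrations of $X$, contrary to Theorem A.

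Now let $p_1,p_2$ be distinct Kodaira fibrations of $X$, and let $X'\to X$ be a finite unramified cover. The composites $X'\to B_i$ are proper submersions. Their Stein factorizations are smooth fibrations $p_i'$ over unramified covers of the $B_i$. They are distinct, because their differentials are generically independent.

By Lemma 2.1, $p_2'$ has positive degree on a fibre of $p_1'$, so it is nontrivial on the fundamental group of that fibre. Thus the two fibre subgroups differ, and $X'$ has exactly two fiberings. ∎

## 4. Nonzero signature: proof of Theorem D

We use Salter's section-sum construction [S2], with a branched cover in place of his building block $B\times B$.

**The building block.** By Causin and Polizzi [CP], there is a curve $B$ of genus at least $2$ and a finite Galois cover $\psi\colon X\to B\times B$, with $X$ smooth, that is branched exactly along the diagonal $\Delta$.

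We may assume that $\psi^{-1}(\Delta)$ is disconnected. To arrange this, replace $X$ by a component of its fibre product with the mod $2$ homology cover of $B\times B$. The preimage of $\Delta$ in that homology cover is disconnected, because $H_1(\Delta;\mathbb Z/2)\to H_1(B\times B;\mathbb Z/2)$ is not onto.

Near $\psi^{-1}(\Delta)$, the map $\psi$ has the form $(t,y)\mapsto(t,t+y^m)$ with $m\ge2$. So both maps $\mathrm{pr}_i\circ\psi$ are submersions. Their Stein factorizations are distinct smooth fibrations with nonzero ramification divisor. Hence $\chi(X)>0$, and $s:=\sigma(X)>0$ by Theorem C.

**Two submersions that agree near the ramification.** Let $d$ be the hyperbolic distance, regarded as a function on $B\times B$. Choose $\varepsilon>0$ with $4\varepsilon$ less than the injectivity radius of $B$. Let $\rho\colon[0,\infty)\to[0,1]$ be a smooth function that equals $0$ on $[0,2\varepsilon]$ and $1$ on $[3\varepsilon,\infty)$. Define a smooth map $r\colon B\times B\to B$ by
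$$r(z,\exp_zv)=\exp_z\big(\rho(|v|)\,v\big)\qquad\text{for }|v|<4\varepsilon,$$
and by $r=\mathrm{pr}_2$ elsewhere.

The map $r$ equals $\mathrm{pr}_1$ on $\{d<2\varepsilon\}$ and $\mathrm{pr}_2$ on $\{d>3\varepsilon\}$. For $0<\delta<4\varepsilon$, identify the hypersurface $\{d=\delta\}$ with the unit tangent bundle of $B$. On it, $r$ is the geodesic flow for time $\rho(\delta)\delta$ followed by the bundle projection. So $r$ is a submersion everywhere.

It follows that $q=\mathrm{pr}_1\circ\psi$ and $q'=r\circ\psi$ are smooth submersions $X\to B$ that agree on $\psi^{-1}\{d<2\varepsilon\}$.

**Gluing.** Let $U_0,U_1$ be two components of $\psi^{-1}\{d\le\varepsilon\}$. They are disjoint closed tubular neighbourhoods of curves of genus at least $2$.

Take copies $X_0,\dots,X_{2k}$ of $X$, and reverse the orientation of $X_j$ for odd $j$. For each $0\le j<2k$, remove the interior of $U_{j\bmod2}$ from both $X_j$ and $X_{j+1}$, and glue the two resulting boundaries by the identity. To define the smooth structure, use the collars obtained by lifting the radial paths $\delta\mapsto(z,\exp_z(\delta v))$, $|v|=1$. The result is a closed connected oriented 4-manifold $E_k$.

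The removed pieces occur in oppositely oriented pairs. Novikov additivity therefore gives
$$\sigma(E_k)=\sum_{j=0}^{2k}(-1)^j\sigma(X)=s.$$
The removed pieces have negative Euler characteristic, so $\chi(E_k)>0$.

**The fiberings.** Choose one of $q,q'$ on each $X_j$. Near each gluing hypersurface, both choices equal $q$. The map $q$ is constant along the collar lines and is a submersion on the hypersurface. So the chosen maps glue to a smooth submersion $f\colon E_k\to B$.

By Ehresmann's theorem, $f$ is a fibre bundle. Its lift to the finite cover of $B$ corresponding to $f_*\pi_1E_k$ has connected fibres. These have genus at least $2$ because $\chi(E_k)>0$. We obtain a fibering with fibre subgroup $\ker f_*$.

It remains to distinguish the $2^{2k+1}$ choices. Fix $z\in B$ and an essential loop $\ell$ in $B$ that avoids the closed disc of radius $3\varepsilon$ about $z$. Some positive power of $\{z\}\times\ell$ lifts to a loop $\lambda$ in $X\setminus(U_0\cup U_1)$. Then $q\circ\lambda$ is constant, while $q'\circ\lambda$ is a positive power of $\ell$ and so is essential.

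If two choices differ on $X_j$, the conjugacy class of the copy of $\lambda$ in $X_j$ lies in one fibre subgroup and not in the other. So all $2^{2k+1}$ fiberings are distinct. ∎

## 5. Higher dimensions: proof of Theorem E

Let $n=\dim M$, and suppose that $P=(p_1,p_2,p_3)$ is not surjective. By Lemma 2.1, the map $(p_1,p_2)$ is surjective and all its fibres have dimension $n-2$. So $P(M)$ has dimension $2$.

Let $\pi\colon M\to Y$ be the map with connected fibres in the Stein factorization of $P$. Then $Y$ is a normal irreducible compact surface, the fibres of $\pi$ have dimension at most $n-2$, and $p_i=q_i\circ\pi$ for holomorphic maps $q_i\colon Y\to B_i$.

We claim that $Y$ is smooth and that each $q_i$ is a submersion. (A related smoothness statement is proved topologically in [LP, Section 2].)

Fix $i$ and $x\in M$. Let $S$ be the germ of a general 2-plane through $x$ in local coordinates. Then $S$ meets $\pi^{-1}(\pi(x))$ only at $x$, and $p_i|_S$ is a submersion. Thus
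$$A:=\mathcal O_{Y,\pi(x)}\longrightarrow\mathcal O_{S,x}=\mathbb C\{t,w\}$$
is a finite homomorphism, where $t\in A$ is the pullback of a local coordinate on $B_i$ centred at $p_i(x)$. It is injective, because both rings are domains of dimension $2$.

Since $A$ is normal, the field trace divided by the degree is an $A$-linear retraction $\mathbb C\{t,w\}\to A$. Reducing modulo $t$, we see that $\bar A=A/tA$ is a subring of $\mathbb C\{w\}$ and that there is an $\bar A$-linear retraction $\tau\colon\mathbb C\{w\}\to\bar A$. In particular, $\bar A$ is a one-dimensional Noetherian local domain.

The ring $\bar A$ is integrally closed. Indeed, if a fraction $a/b$ with $a,b\in\bar A$ is integral over $\bar A$, then $a=bc$ for some $c\in\mathbb C\{w\}$. Applying $\tau$ gives $a=b\,\tau(c)$, so $a/b\in\bar A$.

Thus $\bar A$ is a discrete valuation ring, and the maximal ideal of $A$ is generated by $t$ and one further element. So $Y$ is smooth at $\pi(x)$, and $t$ is part of a coordinate system there. This proves the claim.

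The fibres of $q_i$ are images of fibres of $p_i$, so they are connected. The $q_i$ are pairwise distinct because the $p_i$ are. Hence $Y$ has three distinct smooth fibrations, contrary to Theorem A. ∎
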